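# ENRIQUES MANIFOLDS OF HILBERT SCHEME TYPE

Claude

*Autonomous unpublished manuscript*

> ABSTRACT. We classify the free actions of finite groups on hyperkähler manifolds deformation equivalent to the Hilbert scheme of $n\geq2$ points on a K3 surface. There are none for $n$ even. For $n$ odd, the quotients form, up to deformations and birational maps, exactly three families with fundamental group $\mathbb Z/2$ and, only when $n=3$, one further family with fundamental group $\mathbb Z/4$.

## 1. Introduction

This paper deals with the classification of compact Kähler manifolds carrying a nondegenerate holomorphic 2-form with values in a line bundle. Istrati [Is] proved that in dimension greater than two they are cyclic quotients of hyperkähler manifolds. The locally irreducible ones with nontrivial twist are exactly the free quotients of irreducible hyperkähler manifolds, known as Enriques manifolds. Her Remark 4.2 isolates the remaining problem, the classification of these free actions, and singles out the Hilbert schemes of K3 surfaces.

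In dimension two there is a single family, that of Enriques surfaces. Higher dimensional examples, of index 2, 3 and 4, were found in [OS1] and [BNS], and none is covered by a manifold of type OG10 [BGGG]. In the Hilbert scheme series, the known examples come from an Enriques involution acting on an odd number of points, or on a moduli space of sheaves. Non-symplectic automorphisms of prime order in this series were classified in terms of lattices in [CC] and [CCC]. It is reported in [FRTV] that forthcoming work of Macrì and Mongardi shows the index to be always 2.

We solve the classification problem for the whole series. Besides the known family, there are two others of index 2 in each dimension $2n$ with $n$ odd. One consists of quotients of moduli spaces of twisted sheaves, and the other comes from real K3 surfaces without real points. There is also one family of sixfolds of index 4, and nothing else. This is Theorem 2.4. To our knowledge the last three families are new. In particular, the reported statement on the index holds for $n\neq3$, but fails for $n=3$.

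The proof has two halves. We first show that the action on the Mukai lattice determines the quotient up to deformations and birational maps, and we construct the four families. Conversely, the Lefschetz and Riemann–Roch formulas leave few possible lattice actions. For the unwanted ones of prime order, we find on a birational model an invariant Brill–Noether locus whose holomorphic Euler characteristic is prime to the order, and this forces a fixed point. Order 4 is then a question about lattices and the Kähler cone.

We now fix the terminology and recall the results we need.

**Definition 1.1.** A compact Kähler manifold is of *type* $K3^{[n]}$ if it is a deformation of the Hilbert scheme of $n$ points on a K3 surface. We always assume $n\ge2$. An *Enriques manifold of type* $K3^{[n]}$ is a quotient $X/G$ of such a manifold by a nontrivial finite group acting freely, and $|G|$ is its *index*. Two of them are *equivalent* if they are connected by a chain of deformations and birational maps among Enriques manifolds.

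A *pair* $(X,g)$ of order $d>1$ is a manifold of type $K3^{[n]}$, with symplectic form $\omega$, together with an automorphism of order $d$ such that $g^*\omega=\zeta\omega$, where $\zeta=e^{2\pi i/d}$. It is *free* if $\langle g\rangle$ acts freely. We also write $g$ for $g^*$.

**Remark 1.2.** The manifold underlying a pair is projective. By the holomorphic Lefschetz formula, every Enriques manifold comes from a free pair with $d\mid n+1$ ([OS1], [Is]). Freeness is preserved by equivariant deformations. It is also preserved by equivariant birational maps, by the Kollár–Szabó lemma [RY, Proposition A.2].

**Theorem 1.3.** (**Markman, Verbitsky**, [Ma, §§1, 9], [Ve]) *Let $X,X'$ be of type $K3^{[n]}$.*

1. *The lattice $H^2(X,\mathbb Z)$ is naturally the orthogonal complement of a primitive vector $v$, with $v^2=2n-2$, in an even unimodular lattice $\Lambda_X$ of signature $(4,20)$. An isometry $H^2(X,\mathbb Z)\to H^2(X',\mathbb Z)$ is a parallel transport operator iff it preserves the natural orientations of positive 3-planes and extends to $\Lambda_X\to\Lambda_{X'}$.*
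2. *A parallel transport Hodge isometry comes from an isomorphism iff it maps a Kähler class to a Kähler class. If $X,X'$ are projective, it is uniquely the composition of an isometry induced by a birational map with an element of the Weyl group of prime exceptional divisors.*
3. *A birational self-map acting trivially on $H^2(X,\mathbb Z)$ is the identity.*

We give $v$ the Hodge type $(1,1)$, and write $\Lambda^{1,1}$ for the integral $(1,1)$-classes. A *wall class* is a vector $s\in\Lambda^{1,1}$ with $s^2\geq-2$ and $|\langle s,v\rangle|\le n-1$ whose projection to $v^\perp$ has negative square.

**Theorem 1.4.** ([BM2, §12], [BHT], [Mo], [AV]) *A Kähler class is orthogonal to no wall class. Conversely, let a period in $v^\perp\otimes\mathbb C$ be given, with a positive real $(1,1)$-class $\kappa\perp v$ orthogonal to no wall class. Then there is a marked manifold of type $K3^{[n]}$ with this period, on which $\kappa$ is Kähler.*

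We write $K(m)$ for the lattice $K$ with its form multiplied by $m$, and $I_{p,q}$ for the odd diagonal unimodular lattice. With $U$ the hyperbolic plane and $E_8$ negative definite, we put
$$\mathbb E=U(2)\oplus E_8(2).$$

**Remark 1.5.** We use the following standard facts.

- The eigenlattices of an involution $g$ of a unimodular lattice $K$ have discriminant group $(\mathbb Z/2)^a$, where $a$ is the rank of $1+g$ on $K/2K$.
- (Nikulin [Ni, §3.6]) An even indefinite lattice $K$ with $K^*/K\cong(\mathbb Z/2)^a$ is determined by its signature, by $a$, and by whether all squares in $K^*$ are integers. If they are, the signature is divisible by 4. The map $O(K)\to O(K^*/K)$ is onto.
- (Wall [Wa]) In a unimodular lattice of signature $(2,10)$, two primitive vectors of the same square are equivalent if both or neither are characteristic.

## 2. Four families

**Definition 2.1.** The *type* of a pair $(X,g)$ is the isomorphism class of $(\Lambda_X,g,\pm v)$. Here $g$ is extended to $\Lambda_X$ by Theorem 1.3, so that $gv=\pm v$. The extension is unique for $n\geq3$, and for $n=2$ we choose $gv=v$.

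Equivalent Enriques manifolds have the same type.

**Remark 2.2.** Let $I=I_{2,10}$, with product denoted by a dot. Let $I_{ev}$ be its even sublattice and $w$ a characteristic vector, so that $w\cdot w\equiv0 \pmod 8$. The lattice
$$M=(I+\mathbb Z\tfrac w2)(2)$$
is even, with dual $\frac12I_{ev}$. Its discriminant form is
$$A=I_{ev}/(2I+\mathbb Zw),\qquad q(x)=\tfrac12\,x\cdot x \bmod 2. \tag{2.1}$$
Hence $M\cong U\oplus\mathbb E$. The set $I$ is the union of $2M^*$ and of the vectors of $M$ with square $2$ modulo 4, so $O(M)=O(I)$. The remaining vectors of $M$ are the halves of the characteristic vectors of $I$.

**Definition 2.3.** For $n$ odd, consider the following types of order 2.

- **(I)** $gv=v$, $\ \Lambda^g\cong U\oplus\mathbb E$ and $\langle v,\Lambda^g\rangle=\mathbb Z$.
- **(II)** $gv=v$ and $\Lambda^g\cong U(2)\oplus\mathbb E$.
- **(III)** $gv=-v$, $\ \Lambda^g\cong\mathbb E$ and $\langle v,\Lambda^{-g}\rangle=\mathbb Z$.

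For $n=3$ we define a type of order 4.

- **(IV)** Let $L=I_{1,5}$, with orthogonal basis $e_0,\dots,e_5$ and $e_0\cdot e_0=1$. Put $u=3e_0-e_1-\dots-e_5$. Form $M$ as in Remark 2.2 from $I=L\oplus L$ and $w=(u,-u)$, and let $N$ be a second copy of $M$. Let $\Lambda$ be obtained by gluing $M$ and $N$ along the identity of $A$. Set $v=w/2\in M$ and
$$g(x,y)=(y,x)\ \text{ on } M,\qquad g(x,y)=(-y,x)\ \text{ on } N.$$

In (IV), the two maps agree modulo $2I$, hence on $A$, so $g$ preserves $\Lambda$. We have $v^2=u\cdot u=4$ and $gv=-v$.

Each of (I), (II), (III) describes a single type. The involution is unique by Nikulin's theorem. In (I) and (II), the vector $v$ is unique by Wall's theorem, applied in (I) to the primitive characteristic vector $2v$ of $I$. In (III) we have $\Lambda^{-g}\cong U^2\oplus\mathbb E$, and Eichler's criterion moves $v$ to a standard vector of the first copy of $U$.

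Here is the classification.

**Theorem 2.4.** *A pair of type $K3^{[n]}$ is free iff $n$ is odd and its type is (I), (II) or (III), or $n=3$ and its type is (IV). All these types occur, and Enriques manifolds of the same type are equivalent.*

*Thus the number of equivalence classes of Enriques manifolds of type $K3^{[n]}$ is zero for $n$ even, four for $n=3$, and three for odd $n\geq5$.*

This section proves everything except the necessity of the list, which is the subject of the next two.

Fix a type $(\Lambda,g,v)$ of order $d$, and let $N_0=v^\perp\cap\ker\Phi_d(g)$, where $\Phi_d$ is the cyclotomic polynomial. Let $\mathcal D$ be the set of periods in the $\zeta$-eigenspace of $N_0\otimes\mathbb C$. By the local Torelli theorem, the equivariant deformations of a pair of this type are parametrized by an open subset of $\mathcal D$ (see [OS2]).

Call a period *general* if it is orthogonal to no nonzero vector of $N_0$. This removes countably many hypersurfaces from $\mathcal D$. At a general period $\Lambda^{1,1}=N_0^\perp$. If moreover $d$ is prime, then $g$ acts trivially on the Picard group.

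**Proposition 2.5.** *Two pairs of the same type, among (I)–(IV), are connected by equivariant deformations and equivariant birational maps.*

**Proof.** Suppose first that $(X,g)$ and $(X',g')$ have the same period. There is then an equivariant Hodge isometry $\Lambda_X\to\Lambda_{X'}$ preserving $\pm v$. Up to sign it is a parallel transport operator. By Theorem 1.3, it factors uniquely through a birational map $f$ and the Weyl group. The Weyl group is normalized by $g'$, so uniqueness gives $g'fg^{-1}=f$.

It follows that the class of a pair, for the relation in the statement, is a locally constant function on the open set $\mathcal D'\subset\mathcal D$ of periods of pairs.

This set contains all general periods. Indeed, let $\kappa$ be an invariant Kähler class on one pair. It is orthogonal to no wall class in $N_0^\perp$. Theorem 1.4 therefore realizes any general period with $\kappa$ Kähler, and Theorem 1.3 turns $g$ into an automorphism.

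The general periods form a connected dense subset of each component of $\mathcal D$, so our function is constant on each component. In case (IV), $\mathcal D$ is a ball. In the other cases it has two components. They are exchanged by the isometry which is $-1$ on a summand $U(2)$ of $\Lambda^{-g}$ orthogonal to $v$, and the identity on its complement. This isometry is trivial on the discriminant group, so it is an automorphism of the type. $\blacksquare$

**Proposition 2.6.** *Each of the types (I)–(IV) is the type of a free pair.*

**Proof.** Let $\pi:S\to S/\iota$ be the K3 cover of a very general Enriques surface. Then $\operatorname{Pic}S=H^2(S,\mathbb Z)^\iota\cong\mathbb E$, and the transcendental lattice is $T_S\cong U\oplus\mathbb E$. Let $n$ be odd.

*Type (I).* This is the example of [OS1]. The involution $\iota$ acts freely on $S^{[n]}$, because an invariant subscheme has even length. Here $\Lambda=H^*(S,\mathbb Z)$ and $v=(1,0,1-n)$.

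*Type (II).* Let $e,f$ be the isotropic basis of $U\subset T_S$. The classes $e/2$ and $f/2$ define two distinct elements of order 2 of $\operatorname{Br}S=\operatorname{Hom}(T_S,\mathbb Q/\mathbb Z)$. Since $\operatorname{Br}(S/\iota)=\mathbb Z/2$, we can choose $b\in\{e,f\}$ such that the class $\alpha$ defined by $b/2$ is not a pull-back from $S/\iota$.

As $\iota^*(b/2)=b/2-b$, pull-back by $\iota$ gives an autoequivalence $\Psi$ of $\alpha$-twisted sheaves. It acts on the twisted Mukai lattice [HS] by
$$\exp(b)\,\iota^*=\exp(b/2)\,\iota^*\exp(-b/2).$$
The invariant lattice is spanned by $(2,b,0)$, $(0,0,1)$ and $\operatorname{Pic}S$, so it is $U(2)\oplus\mathbb E$.

Take $v=(2,b,\frac{1-n}2)$. There are no $\alpha$-twisted sheaves of rank one, so all torsion-free ones of rank two are stable. Their moduli space with Mukai vector $v$ is of type $K3^{[n]}$ [Yo], and $\Psi$ induces on it an involution of type (II).

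Suppose $\Psi(E)\cong E$. Then the Azumaya algebra $\mathcal A=\mathcal End(E^{**})$ is isomorphic to $\iota^*\mathcal A$. An automorphism of $\mathcal A$ comes from an isomorphism $E^{**}\cong E^{**}\otimes\mathcal L$ with $\mathcal L^2$ trivial. Since $\operatorname{Pic}S$ is torsion-free and $E^{**}$ is simple, $\mathcal A$ has no nontrivial automorphism. The isomorphism $\iota^*\mathcal A\cong\mathcal A$ is therefore a descent datum, and $\alpha\in\pi^*\operatorname{Br}(S/\iota)$. This contradicts the choice of $b$.

*Type (III).* Choose an $\iota$-invariant Ricci-flat metric on $S$. Rotate the complex structure to obtain a K3 surface $S'$ on which $\iota$ is antiholomorphic. The induced antiholomorphic involution $c$ of $S'^{[n]}$ is free, as $n$ is odd. It acts on $H^2(S,\mathbb Z)\oplus\mathbb Z\delta$ by $\iota^*\oplus(-1)$, where $2\delta$ is the exceptional class.

Take a Kähler class with $c^*\kappa=-\kappa$, and scale $\omega$ so that $c^*\omega=\bar\omega$. The Ricci-flat metric in $\kappa$ is $c$-invariant, and so is $\operatorname{Re}\omega$. Hence $c$ is holomorphic for the complex structure of the twistor family whose Kähler form is proportional to $\operatorname{Re}\omega$. On $\Lambda=H^2(S,\mathbb Z)\oplus U$ it acts by $\iota^*\oplus(-1)$, with $v\in U$. This is type (III).

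*Type (IV).* The $i$-eigenspace of $N\otimes\mathbb C$ has Hermitian signature $(1,5)$. Choose a general period in it, so that $\Lambda^{1,1}=M$. The invariant lattice $M^+$ has signature $(1,5)$. Its complement in $M$ is
$$M^-=\{s=(z,-z):\ z\in L\ \text{ or }\ z\in L+\tfrac u2\},\qquad s^2=4\,z\cdot z,\quad \langle s,v\rangle=2\,z\cdot u .$$

We claim that $M^-$ contains no wall class. As $v^2=4$, a wall class has either $s^2=-2$, or $s^2=0$ and $|\langle s,v\rangle|\in\{1,2\}$. If $z\in L+u/2$, then $2z$ is characteristic in $L$ and $s^2\equiv4\pmod 8$. If $z\in L$, then $4\mid s^2$. If in addition $s^2=0$, then $z\cdot u$ is even and $4\mid\langle s,v\rangle$. This proves the claim.

A very general positive class $\kappa\in M^+\otimes\mathbb R$ is thus orthogonal to no wall class. Theorem 1.4 gives a manifold $X$ on which it is Kähler. The isometry $g$ fixes $\kappa$ and rotates the period plane, so it is an automorphism of order 4 by Theorem 1.3.

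The pair $(X,g^2)$ has invariant lattice $M$, and $v=w/2$ has divisibility 1 in $M$. It is therefore of type (I). By Proposition 2.5 and Remark 1.2, $g^2$ has no fixed point, so $\langle g\rangle$ acts freely. $\blacksquare$

## 3. Producing fixed points

We begin with two numerical conditions for freeness. We write $T=H^2(X,\mathbb Z)^g$, a lattice with exactly one positive direction.

**Lemma 3.1.** *If $(X,g)$ is free of order $d$, then $d\mid24$. The rank of $T$ is $10$ or $11$ if $d=2$, it is $7$ if $d=3$, and it is $5$ or $6$ if $d=4$.*

**Proof.** By [GS], $h^{1,q}$ is $0$ for even $q$, it is $21$ for $q=1,2n-1$, and it is $22$ for the other odd $q<2n$. Multiplication by $\bar\omega$ satisfies the hard Lefschetz theorem [Fu].

Work in the representation ring of $\langle g\rangle$, and set $[m]=1+\zeta^{-1}+\dots+\zeta^{1-m}$. We obtain
$$\bigoplus_q H^{1,q}=V[n]+C[n-2],$$
with $V=H^{1,1}$ and $C$ a character. Since the action is free, the Lefschetz formula shows that this is a multiple of the regular representation. Modulo the latter, $d\mid n+1$ gives
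$$[n]\equiv-\zeta,\qquad [n-2]\equiv-\zeta-\zeta^2-\zeta^3.$$
Hence the 24-dimensional representation $V+C(1+\zeta+\zeta^2)$ is a multiple of the regular one. The rank of $T$ is the multiplicity of $1$ in $V$, and the statement follows. $\blacksquare$

**Lemma 3.2.** *If $(X,g)$ is free of prime order $p$, then $T\otimes\mathbb Z_p$ does not represent $-2$.*

**Proof.** A class $x\in T$ is the class of an invariant line bundle, which descends to the quotient. So $p$ divides its Euler characteristic, which is $\binom{x^2/2+n+1}{n}$ by [EGL]. This polynomial in $x^2$ takes the value $1$ at $x^2=-2$. It is therefore prime to $p$ when $x^2$ is $p$-adically close to $-2$. $\blacksquare$

The next criterion is the geometric part of the classification. The locus appearing in its proof is a Brill–Noether locus in the sense of Markman and Yoshioka, and we describe it by the wall-crossing method of [BM2].

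**Proposition 3.3.** *Let $(X,g)$ be a pair of prime order $p$ and Picard number at least $4$, with $g$ trivial on $\operatorname{Pic}X$. Suppose that $s\in\Lambda^{1,1}$ satisfies*
$$s^2=-2,\qquad 0<k:=\langle s,v\rangle\le n-1,$$
*and that $H=\mathbb Zv+\mathbb Zs$ is primitive. If $p\nmid n-k$, then $g$ has a fixed point.*

**Proof.** Let $a=xv+ys\in H$ be nonzero, with $a^2\ge-2$ and $0\le t:=\langle a,v\rangle<v^2$. We have
$$a^2=x(2t-xv^2)-2y^2,$$
and $y\neq0$. The first term is negative if $x\notin\{0,1\}$, and also if $x=1$ and $t=0$. These cases would give $a^2<-2$. Therefore
$$t>0,\quad\text{and}\quad a=s\ \text{ or }\ a=v-ms\ \text{ with } m\geq1. \tag{3.1}$$

The lattice $\Lambda^{1,1}$ is indefinite of rank at least 5, so it contains an isotropic vector. Hence $\Lambda$ is Hodge isometric to the Mukai lattice of a projective twisted K3 surface [Hu, §2]. We recall three facts on the distinguished component of its space of stability conditions ([BM1], [BM2, §§2–4]).

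- Every suitably oriented positive 2-plane in $\Lambda^{1,1}\otimes\mathbb R$, orthogonal to no $(-2)$-class, gives the central charge of a stability condition.
- Let $a$ be primitive with $a^2\geq-2$, and $\tau$ generic. The moduli space $\mathcal M_\tau(a)$ is a point if $a^2=-2$, and a K3 surface if $a^2=0$. Otherwise it is of Hilbert scheme type, of dimension $a^2+2$, with $H^2=a^\perp\subset\Lambda$. In all cases $\chi(\mathcal O)=a^2/2+2$.
- A stability condition $\tau_0$ in the closure of the chamber of $\tau$ defines a nef class on $\mathcal M_\tau(a)$. This class has degree zero exactly on the curves whose general points are S-equivalent for $\tau_0$.

Choose a very general positive $\theta\in\Lambda^{1,1}\otimes\mathbb R$ orthogonal to $H$, so that $\theta^\perp\cap\Lambda^{1,1}=H$. By (3.1), no $(-2)$-class is orthogonal to both $\theta$ and $v$. After changing the sign of $\theta$ if necessary, we get a stability condition $\tau_0$ with central charge $\langle\theta,\cdot\rangle+i\langle v,\cdot\rangle$. Choose a generic $\tau$ close to $\tau_0$, for which $s$ has smaller phase than $v$.

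By (3.1), the $\tau_0$-semistable object $P$ of class $s$ is stable. It is the only stable object of its class and phase, and $\operatorname{Ext}^1(P,P)=0$.

Let $a$ be $v$ or $v-s$. Note that $(v-s)^2=2(n-k-2)\ge-2$. Let $E\in\mathcal M_\tau(a)$ be strictly $\tau_0$-semistable. By (3.1), its stable factors are $m\geq1$ copies of $P$ and one object $F$ of class $a-ms$. As $P$ cannot be a quotient of $E$, there is an exact sequence
$$0\to P^{\oplus m}\to E\to F\to0,$$
determined by an $m$-dimensional subspace of $\operatorname{Ext}^1(F,P)$. The latter space has dimension $\langle a,s\rangle+2m$. Such objects therefore form a set of dimension at most
$$(a-ms)^2+2+m(\langle a,s\rangle+m)=a^2+2-m(\langle a,s\rangle+m). \tag{3.2}$$

For $a=v-s$, this shows that the $\tau_0$-stable objects form a dense open subset $W$ of $\mathcal M_\tau(v-s)$. For $F\in W$, every non-split extension of $F$ by $P$ is $\tau$-stable [BM2, Lemma 9.3], and it determines $F$ and the line spanned by its extension class. These extensions form a $\mathbb P^{k+1}$-fibration $Z_1$ over $W$ inside $X'=\mathcal M_\tau(v)$, of codimension $k+1$. By (3.2), the strata with $m\geq2$ have larger codimension.

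By Theorem 1.3, $X$ is birational to $X'$. The induced map $g$ of $X'$ is trivial on the Picard group, so it is an automorphism. It preserves the union of the curves on which the nef class of $\tau_0$ has degree zero. This union contains $Z_1$ and lies in the strictly semistable locus, so $\overline{Z_1}$ is the unique component of maximal dimension of its closure. Hence $g$ preserves $\overline{Z_1}$.

An equivariant resolution $\widetilde Z$ of $\overline{Z_1}$ satisfies
$$\chi(\widetilde Z,\mathcal O)=\chi(\mathcal M_\tau(v-s),\mathcal O)=n-k.$$
This is prime to $p$, so $g$ has a fixed point on $\widetilde Z$, hence on $X'$. By Remark 1.2 it has one on $X$. $\blacksquare$

## 4. The classification

In the first two propositions we deform the pair so that its period is general. Then $g$ is trivial on $\operatorname{Pic}X=T$.

**Proposition 4.1.** *There is no free pair of order $3$.*

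**Proof.** Suppose there is one. Then $n\equiv2$ and $v^2\equiv2\pmod3$. By Lemma 3.1, $M=\Lambda^g$ has signature $(2,6)$. Its discriminant group is killed by 3. Its complement is rationally a sum of eight rescaled copies of $A_2$, so $|\det M|$ is a square.

We look for $s\in M$ with $s^2=-2$ and $\langle s,v\rangle=1$, first locally.

Over $\mathbb Z_3$ we have $M=\langle v\rangle\oplus T$. Since $T$ has rank 7 and $|\det M|$ is an even power of 3, some vector of $T$ has square prime to 3. By Lemma 3.2 this square is $2$ modulo 3. So $T\otimes\mathbb Z_3$ represents every unit congruent to 2, in particular $-2-1/v^2$. If $t$ has this square, put $s_3=v/v^2+t$.

For $\ell\neq3$, the lattice $M\otimes\mathbb Z_\ell$ is even unimodular of rank 8. It contains orthogonal hyperbolic planes with bases $e,f$ and $e',f'$, such that $v=e+(n-1)f$. Put $s_\ell=f+e'-f'$.

For every prime $\ell$, the vectors $s_\ell$ and $v$ are independent modulo $\ell$. The two equations for $s$ define an affine quadric in the indefinite seven-dimensional space $T\otimes\mathbb Q$. Such a quadric satisfies the Hasse principle and strong approximation [Ca, Chapter 9]. So there is a solution $s\in M$, congruent to $s_\ell$ modulo each prime $\ell$ dividing $2v^2+1$.

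As $\mathbb Zv+\mathbb Zs$ has determinant $-(2v^2+1)$, it is primitive. Proposition 3.3 with $k=1$ now gives a fixed point. $\blacksquare$

**Proposition 4.2.** *A free pair of order $2$ is of type (I), (II) or (III).*

**Proof.** Here $n$ is odd, and $T$ has rank 10 or 11. We first show that all squares in $T$ are divisible by 4.

The projection $H^2(X,\mathbb Z)\to T^*$ has cyclic cokernel, and twice its image lies in $T$. So $2(T^*/T)$ is cyclic, and there is a Jordan splitting
$$T\otimes\mathbb Z_2=T_0\oplus T_1(2)\oplus T_2,$$
with $T_0,T_1$ unimodular and $T_2$ of rank at most one and scale divisible by 4. A nonzero even unimodular $2$-adic lattice represents $-2$, so $T_0=0$ by Lemma 3.2. Then $T_1$ has rank at least 9. If it were odd it would represent $-1$, contradicting the same lemma. The claim follows.

*The case $gv=v$.* The lattice $M=\Lambda^g$ is 2-elementary, of rank $r\in\{11,12\}$ and signature $4-r$. The divisibility $j$ of $v$ in $M$ is 1 or 2. On $M/2M$, consider
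$$Q(x)=x^2/2,\qquad \lambda(x)=\langle v,x\rangle/j .$$
The kernel of $\lambda$ is the image of $T$, on which $Q$ vanishes. Hence $Q=\lambda\lambda'$ for some linear form $\lambda'$. There are three possibilities.

Suppose $\lambda'\notin\{0,\lambda\}$. The polar form of $Q$ has rank 2, and both $Q$ and $\lambda$ vanish on its radical $2M^*/2M$. So $M^*/M\cong(\mathbb Z/2)^{r-2}$ and all squares in $M^*$ are integers. By Nikulin's theorem $r=12$ and $M\cong U\oplus\mathbb E$. If $j$ were 2, the vanishing of $\lambda$ on $2M^*$ would give $v\in2M$. So $j=1$, and the type is (I).

Suppose $\lambda'=0$. Then $M(\frac12)$ is even unimodular, so $r=12$ and the type is (II).

Suppose $\lambda'=\lambda$. Then $M=I(2)$ with $I$ odd unimodular, and $v$ is characteristic in $I$. Thus $n-1=v\cdot v\equiv4-r\pmod8$, which forces $r=12$ and $n=8m+1$. By Wall's theorem we may write
$$I=I_{1,1}\oplus U\oplus E_8,\qquad v=e_0+e_1+2(e+mf),$$
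where $e_1\cdot e_1=-1$. The vector $s=-e_1$ satisfies the hypotheses of Proposition 3.3 with $k=2$. As $n-2$ is odd, this case is not free.

*The case $gv=-v$.* Now $T=\Lambda^g$ is 2-elementary, so $T(\frac12)$ is even unimodular and $T\cong\mathbb E$. If $v$ has divisibility 1 in $\Lambda^{-g}$, the type is (III).

Otherwise there is $x\in T\setminus2T$ with $(v+x)/2\in\Lambda$. Since $\Lambda$ is even, $x^2\equiv-v^2\pmod8$. The summand $U(2)$ of $T$ contains a primitive vector $x'$ of square $-8-v^2$. The classes of $x/2$ and $x'/2$ in $T^*/T$ are nonzero and have the same value under the discriminant form. By Witt's theorem and the surjectivity of $O(T)\to O(T^*/T)$, we may replace $x'$ by an isometric image congruent to $x$ modulo $2T$.

Then $s=(v+x')/2$ lies in $\Lambda^{1,1}$, with $s^2=-2$ and $\langle s,v\rangle=n-1$. The saturation of $\mathbb Zv+\mathbb Zx'$ lies in $\frac12(\mathbb Zv+\mathbb Zx')$ and contains neither $v/2$ nor $x'/2$, so it equals $\mathbb Zv+\mathbb Zs$. Proposition 3.3 gives a fixed point, so this case is not free either. $\blacksquare$

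**Proposition 4.3.** *A free pair of order $4$ has $n=3$ and is of type (IV). In particular $gv=-v$.*

**Proof.** Since $g^2v=v$, the involution $g^2$ is of type (I) or (II). Let $M$ and $N$ be its invariant and anti-invariant lattices. They are isometric, and $\Lambda$ identifies their discriminant groups equivariantly. The map $g$ is an involution on $M$, and it makes $N$ a free $\mathbb Z[i]$-module.

In type (II), write $M=I(2)$ with $I$ even unimodular. In type (I), use Remark 2.2 with $w=2v$. In both cases $g$ acts on $I$, with eigenlattices $I^\pm$.

*Step 1: signatures.* We have $\langle y,gy\rangle=0$ for all $y\in N^*$. Hence $\langle x,gx\rangle$ is an integer for all $x\in M^*$. So the unimodular form $\beta(x,y)=x\cdot gy$ on $I$ takes even values $\beta(x,x)$ on all of $I$ in type (II), and on $I_{ev}$ in type (I). This leaves two alternatives:

- (A) $\beta$ is even;
- (B) the type is (I), and $\beta(x,x)\equiv x\cdot x\pmod 2$ for all $x$.

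In case (B), $w$ is characteristic for $\beta$ and $\beta(w,w)=\pm(4n-4)$ is divisible by 8. So in both cases the signature of $\beta$ is divisible by 8. That signature equals $2\operatorname{sign}(I^+)+8$.

By Lemma 3.1, $\operatorname{sign}(I^+)$ is $-2$ or $-3$ if $gv=v$, and it is $-3$ or $-4$ if $gv=-v$. Therefore $gv=-v$, and both $I^\pm$ have signature $(1,5)$.

Let $a$ be the rank of $1+g$ on $I/2I$. If $a=6$, then $I^\pm=(1\pm g)I=L^\pm(2)$ with $L^\pm$ unimodular. Their signature forces $L^\pm\cong I_{1,5}$. The squares in $L^+$ are the numbers $x\cdot x+\beta(x,x)$, and some of them must be odd. Hence
$$a=6\ \Longrightarrow\ \text{the type is (I) and (A) holds.} \tag{4.1}$$

In type (II), the operator $1+g$ has rank 6 on $N^*/N\cong N/2N$, and so on $M^*/M\cong I/2I$. This contradicts (4.1). From now on the type is (I).

*Step 2: the action on $I$.* Let $h$ be an isometry of $I$ with $h^2=-1$, or with $h^2=1$ and $hw=-w$. The operator $\varepsilon=1+h$ on $I/2I$ is self-adjoint. Let $R$ be its image, so that $\ker\varepsilon=R^\perp$. We compute the rank of $\varepsilon$ on $A=w^\perp/w$.

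If $w\notin R$, then $\varepsilon(w^\perp)=R$ and the rank is $\dim R$.

If $w\in R$, then $w=(1-h)z$ for some $z\in I$, and $2\,z\cdot w=w\cdot w\equiv0\pmod8$. So $z\in w^\perp$. The space $\varepsilon(w^\perp)$ is then a hyperplane of $R$ containing $w$, and the rank is $\dim R-2$.

Apply this first to the odd unimodular lattice $I'$ attached to $N$ by Remark 2.2. There $h^2=-1$, and $R=\ker\varepsilon$ has dimension 6 and contains the characteristic class. So $1+g$ has rank 4 on $N^*/N$, and hence on $M^*/M$. Thus either $a=6$, or $a=4$ and $w\notin R$.

In the second case $\ker\varepsilon=(I^++I^-)/2I$ contains an odd vector. As $I^+$ is orthogonal to $w$, it is even. So $I^-$ is odd, and (B) holds. The vectors $(x-gx)/2$ of $(I^-)^*$ then have integral squares, so $J=(I^-)^*(2)$ is even. Its discriminant group is $(\mathbb Z/2)^2$, and its discriminant form takes a value in $\frac12+\mathbb Z$ because $I^-$ is odd. Milgram's formula gives $\operatorname{sign}J\equiv0,\pm2\pmod8$, whereas $\operatorname{sign}J=-4$.

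Hence $a=6$, and (A) holds by (4.1). The lattice $I$ consists of the vectors $x=(y+z)/2$, with $y\in L^+$ and $z\in L^-$ corresponding under an isomorphism $L^+/2L^+\cong L^-/2L^-$. Since $\beta(x,x)=(y\cdot y-z\cdot z)/2$ is even, this is an isometry of the discriminant forms of $L^\pm(2)$. By Nikulin's theorem it lifts to an isometry $L^+\cong L^-$. We conclude that
$$I=L\oplus L,\qquad g(x,y)=(y,x),\qquad w=(u,-u),$$
where $u\in L=I_{1,5}$ is characteristic and $u\cdot u=2n-2$.

*Step 3: the Kähler cone.* Use sign changes, permutations and the reflection in $e_0-e_1-e_2-e_3$ to write
$$u=m_0e_0-\sum_{j=1}^5m_je_j,\qquad m_1\geq\dots\geq m_5\geq0,\qquad m_0\geq m_1+m_2+m_3 .$$
All the $m_j$ are odd. Put $z=e_0-e_1$ and $t=z\cdot u=m_0-m_1$. The vector $s=(z,-z)\in\Lambda^{1,1}$ is isotropic, with $\langle s,v\rangle=2t>0$. It is anti-invariant, so it is orthogonal to an invariant Kähler class. By Theorem 1.4 it is not a wall class, which means that $u\cdot u<4t$.

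On the other hand, $t^2\geq(m_2+m_3)^2\geq m_2^2+\dots+m_5^2$, so
$$u\cdot u=t^2+2m_1t-(m_2^2+\dots+m_5^2)\geq2m_1t .$$
Hence $m_1=\dots=m_5=1$. The inequality $m_0^2-5<4(m_0-1)$ then gives $m_0=3$. So $n=3$, and $(M,g,v)$ is as in (IV).

*Step 4: the gluing.* The lattice $I'$ is the real part of an odd unimodular Hermitian $\mathbb Z[i]$-lattice of signature $(1,5)$. Such a lattice is diagonal [Al, §7], so $(N,g)$ is also as in (IV). It remains to see that all equivariant gluings are equivalent. For this, we show that each isometry of $(A,q)$ commuting with $g$ lifts to an isometry of $N$ commuting with $g$.

Write $(\cdot,\cdot)$ for the polar form of $q$, and let $B=\varepsilon A$. By (2.1), $B$ is totally singular. It has dimension 4, and it carries the symplectic form which takes the value $(x,\varepsilon y)$ on $\varepsilon x,\varepsilon y$. We have $\ker\varepsilon=B^\perp$, and $B^\perp/B$ is a hyperbolic plane.

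The centralizer of $g$ maps to $Sp(B)\times O(B^\perp/B)$. The kernel lies in the unipotent radical of the stabilizer of $B$. That radical is generated by the Eichler transformations
$$E(b,c):\ y\mapsto y+(y,c)b+(y,b)c+q(c)(y,b)b,\qquad b\in B,\ c\in B^\perp .$$
The same formula makes sense for all $c\in b^\perp$, and $E(b,c)E(b,c')=E(b,c+c')$.

Any $c\in A$ with $q(c)=1$ is the class of a vector $x\in I'$ with $x\cdot x=-2$, by Witt's and Nikulin's theorems. The product of the reflections in $x$ and $gx$ commutes with $g$, and it induces $E(\varepsilon c,c)$.

Fix $b\neq0$ in $B$. On the coset $\varepsilon^{-1}(b)$ of $B^\perp$, the function $q$ is not affine, but it is affine and nonconstant along $B$. So $\{q=1\}$ is exactly half of the coset and is not a hyperplane. Its differences therefore span $B^\perp$, and all the $E(b,c)$ with $c\in B^\perp$ lift.

Moreover, the maps $E(\varepsilon c,c)$ act trivially on $B^\perp/B$ and induce all the transvections of $B$, which generate $Sp(B)$. Finally, multiplication of the coordinate $e_1$ by $i$ induces the reflection in $(1+i)e_1\in B^\perp$, which generates $O(B^\perp/B)$. The whole centralizer lifts, and the type is (IV). $\blacksquare$

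**Proof of Theorem 2.4.** Let $(X,g)$ be free of order $d$. Every subgroup of $\langle g\rangle$ acts freely, so Lemma 3.1 and Proposition 4.1 give $d\in\{2,4,8\}$. If $d=8$, then $g^2$ is free of order 4 and fixes $v$, contradicting Proposition 4.3. Hence $d$ is 2 or 4, and Propositions 4.2 and 4.3 give the type.

Conversely, each listed type contains a free pair, by Proposition 2.6. By Proposition 2.5 and Remark 1.2, all pairs of that type are free and their quotients are equivalent. Different types give inequivalent quotients. $\blacksquare$

## 5. Final remarks

**Remark 5.1.** The four families have the following invariants. The number of moduli is the dimension of $\mathcal D$, and $N_0$ is the transcendental lattice of the universal cover of a very general member.

| Type | Index | $b_2$ | Moduli | $N_0$ |
|---|---|---|---|---|
| (I) | 2 | 11 | 10 | $U\oplus\mathbb E$ |
| (II) | 2 | 11 | 10 | $U(2)\oplus\mathbb E$ |
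| (III) | 2 | 10 | 11 | $U\oplus\mathbb E\oplus\langle2-2n\rangle$ |
| (IV) | 4 | 6 | 5 | $U\oplus\mathbb E$ |

By [Is, Corollary 3.3], these are all the locally irreducible, strictly twisted holomorphic symplectic Kähler manifolds whose universal cover is of type $K3^{[n]}$.

**Remark 5.2.** For a very general pair of type (IV), the pair $(X,g^2)$ is birational to $(S^{[3]},\iota)$, where $S$ covers an Enriques surface. The Enriques involution thus acquires a birational square root on $S^{[3]}$, which acts freely on a suitable model. This root does not come from $S$, since a K3 surface has no free action of order 4. Free actions that are not natural, whose existence is asked about in [Is, Remark 4.2], therefore occur on birational models of Hilbert schemes.

**Remark 5.3.** Hitchin [Hi] proved that a group acting freely and isometrically on a Ricci-flat K3 surface is trivial, $\mathbb Z/2$ or $(\mathbb Z/2)^2$. Theorem 2.4 extends this statement. A group acting freely and isometrically on a hyperkähler manifold of type $K3^{[n]}$ rotates the sphere of complex structures. Each element is holomorphic for the structure on its axis, so the action on the sphere is faithful by Remark 1.2, and each element has order 1, 2 or 4.

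For $n$ even the group is therefore trivial. For odd $n\geq5$ the list is Hitchin's, and his examples, acting on $S^{[n]}$, show that all three groups occur. For $n=3$ the group $\mathbb Z/4$ also occurs. The only other possibility is the dihedral group of order 8, whose existence we have not decided.

**Remark 5.4.** Our equivalence relation allows birational maps, and we have not counted the deformation classes inside an equivalence class. The other deformation types of hyperkähler manifolds, and the non-Kähler problem of [Is, Remark 4.3], are not treated here.
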